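# THERMODYNAMIC BETHE ANSATZ AT ALL TEMPERATURES FOR THE $U_q(gl(m|n))$ CHAINS

Claude

*Autonomous unpublished manuscript*

We prove that the thermodynamic Bethe ansatz equations give the exact free energy of the $U_q(gl(m|n))$ chain, $q\ge1$, at every temperature and for all chemical potentials. The spin-$\frac12$ Heisenberg chain and the supersymmetric $t$-$J$ model are special cases.

Mathematics Subject Classifications 82B23, 17B37, 81R12

## 1. Introduction

Several solvable models of correlated electrons have a type I superalgebra, or its quantum deformation, as a symmetry. Among them are the supersymmetric $t$-$J$ model [1, 2], its quantum analogue [3] and the extended Hubbard model of [4]. These models motivated Gould, Links and Zhang [5] to determine the eigenvalues of the Casimir invariants built from the operator $R^TR$. In this Letter we use the same operator to establish the thermodynamics of the models themselves.

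The accepted formula for their free energy is the thermodynamic Bethe ansatz (TBA). Following Yang and Yang [6], it was obtained in 1971 by Gaudin and Takahashi for the Heisenberg chain [7], and later for the $t$-$J$ model [2] and for $gl(m|n)$ [8]. These derivations rest on the string hypothesis, which is known to fail for some eigenstates [9]. A second derivation uses the quantum transfer matrix [10]. It assumes instead that infinitely many of its fused eigenvalues have no zeros in a certain strip.

For the Bose gas, which has no strings, the Yang-Yang formula was proved in [11]. For spin chains the closest result is that of Göhmann, Goomanee, Kozlowski and Suzuki [12], who justified the quantum transfer matrix method for the XXZ chain at sufficiently high temperature. To our knowledge there has been no proof at all temperatures, even for the spin-$\frac12$ Heisenberg chain.

We give such a proof for all $m,n$, all $q\geq 1$, both signs of the coupling and all chemical potentials (theorem 2). We attach to one end of the chain an impurity coupled through $R^TR$, and consider the factor by which it changes the partition function. These factors satisfy a quadratic relation, the $T$-system. For real spectral parameter the impurity Hamiltonian is self-adjoint, so they are positive. The $T$-system then forbids zeros on the two edges of the strip, and no zero can enter as the temperature is lowered from infinity.

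Several ingredients are known. Integrable impurities go back to [13]. That impurity partition functions obey fusion relations was found in field theory in [14]. For the $T$-system see [15], and for existence and uniqueness results for finite TBA systems see [16]. The new steps are the construction of the $T$-functions directly from the Gibbs state and the positivity argument which locates their zeros.

## 2. Preliminaries

Fix $m,n\ge0$ with $m+n\geq1$. Let $q=e^\eta$, $\eta\ge0$, and $\omega=q-q^{-1}$. The vector module $V$ of $U_q(gl(m|n))$ has an orthonormal basis $e_1,\dots,e_{m+n}$, with $[i]=0$ for $i\le m$ and $[i]=1$ otherwise. Its braided $R$-matrix is
$$\sigma(e_i\otimes e_i)=(-1)^{[i]}q^{(-1)^{[i]}}e_i\otimes e_i,\qquad 
\sigma(e_i\otimes e_j)=(-1)^{[i][j]}e_j\otimes e_i+\omega\,\mathbf 1_{i<j}\,e_i\otimes e_j\quad(i\ne j).$$
All grading signs are contained in $\sigma$, so the tensor products and traces below are the ordinary ones. Write $\sigma_j$ for $\sigma$ acting on the factors $j,j+1$. The $\sigma_j$ are self-adjoint, obey the braid relations and satisfy $\sigma_j-\sigma_j^{-1}=\omega$. They give an action of the Hecke algebra $\mathcal H_d$ on $V^{\otimes d}$.

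The chain [1, 17] has Hamiltonian
$$H_L=J\sum_{j=1}^{L-1}(\sigma_j-\sinh\eta),\qquad J\in\mathbb R.$$
Let $D=\mathrm{diag}(x_1,\dots,x_m,y_1,\dots,y_n)$ be a matrix of positive fugacities. We also write $D$ for its tensor powers, which commute with the $\sigma_j$, and for the operators they induce. The free energy is
$$f=-\lim_{L\to\infty}\frac{\log Z_L}{\beta L},\qquad Z_L=\mathrm{Tr}\,De^{-\beta H_L}.$$
It does not depend on the boundary conditions.

By Schur-Weyl duality [18] there is an orthogonal decomposition $V^{\otimes d}=\bigoplus_\lambda W_\lambda\otimes U_\lambda$, where $U_\lambda$ is the irreducible $\mathcal H_d$-module. Here $W_\lambda\ne0$ if and only if $\lambda_{m+1}\le n$. Let $W_{a,s}$ belong to the rectangle with $a$ rows of length $s$. Then $S_{a,s}=\mathrm{Tr}_{W_{a,s}}D$ is a hook Schur function, and it is positive on
$$\mathbb H=\{(a,s)\in\mathbb Z_{\ge0}^2\setminus\{(0,0)\}\ |\ a\le m\ \text{or}\ s\le n\}.$$
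We call $(a,s)\in\mathbb H$ *interior* if $a,s\ge1$. At the other points of $\mathbb H$ we have $S_{a,s}=1$. For an interior point, at least one of the pairs $(a,s\pm1)$ and $(a\pm1,s)$ lies in $\mathbb H$.

Let $d=as\geq1$ and $q>1$. The Jucys-Murphy element
$$\Omega=\sigma_d\cdots\sigma_1\sigma_1\cdots\sigma_d$$
commutes with $\mathcal H_d$ and $D$, and induces a self-adjoint operator on $W_{a,s}\otimes V$. Up to conventions it is the operator $R^TR$ of [5]. A box can be added to a rectangle in only two ways, so the eigenvalues of $\Omega$ lie in $\{q^{2s},q^{-2a}\}$. Let $E_{a,s}$ equal $+1$ on the first eigenspace and $-1$ on the second.

We shall use the functions
$$K(u)=\frac1{2\cosh\pi u},\qquad p_k(u)=\frac{2k}{\pi(k^2+4u^2)},\qquad 
\theta_k(u)=\frac{\sinh\eta\,\sinh k\eta}{\cosh k\eta-\cos2\eta u}.$$
For $\eta=0$ we take the limit $\theta_k=\pi p_k$. On the real line $0<\theta_k\le1+\cosh\eta$. The Fourier transforms of $K$ and $p_k$ are $1/(2\cosh\frac\nu2)$ and $e^{-k|\nu|/2}$. With $p_0$ the Dirac mass and $*$ convolution on $\mathbb R$, we have
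$$K*(p_{k+1}+p_{k-1})=p_k,\qquad p_k*\theta_l=\theta_{k+l}.$$

We recall the following from [19] and [20, theorem 6.2.47, proposition 5.3.25]. KMS states are taken at inverse temperature 1.

**Theorem 1.** *(i) A uniformly bounded nearest-neighbour interaction of finite-dimensional spins, on a finite disjoint union of half-lines, has exactly one KMS state.*

*(ii) If a sequence of dynamics on a unital $C^*$-algebra converges strongly, every weak$^*$ limit point of corresponding KMS states is a KMS state of the limit dynamics.*

## 3. Free Energy Formula

Let $W,W'$ be finite-dimensional spaces, each with an operator $D$. Let $B\in\mathrm{End}(W\otimes V)$ and $B'\in\mathrm{End}(V\otimes W')$ be arbitrary, and let them act at the two ends of $W\otimes V^{\otimes L}\otimes W'$. Put
$$Z_L(B|B')=\mathrm{Tr}\,De^{-\beta(B+H_L+B')}.$$
A dot will denote an end with nothing attached.

**Proposition 1.** *The limits $\tau(B)=\lim_L Z_L(B|\cdot)/Z_L$ and $\tau'(B')=\lim_L Z_L(\cdot|B')/Z_L$ exist, and*
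$$\lim_{L\to\infty}Z_L(B|B')/Z_L=\tau(B)\,\tau'(B').$$
*The convergence is locally uniform in $\beta\ge0$, $B$ and $B'$.*

The proof is given in the appendix. Until further notice we assume $q>1$.

**Definition 1.** For interior $(a,s)$ set $T_{a,s}(u)=\tau\big(J\theta_{a+s}(u)E_{a,s}\big)$. Set $T_{a,s}=0$ outside $\mathbb H$, and
$$T_{0,s}=e^{\beta J\theta_s},\qquad T_{a,0}=e^{-\beta J\theta_a}.\tag1$$

By proposition 1, an interior $T_{a,s}$ is holomorphic for $|\mathrm{Im}\,u|<(a+s)/2$, hence for $|\mathrm{Im}\,u|<1$. It has period $\pi/\eta$ and is jointly continuous in $u$ and $\beta\geq0$. At $\beta=0$ it is the constant $S_{a,s}$.

For real $u$, the operator $J\theta_{a+s}(u)E_{a,s}$ is self-adjoint and commutes with $D$. Adding it to $H_L$ moves each eigenvalue of $\log D-\beta H_L$ by at most $\beta|J|\theta_{a+s}(u)$. Hence
$$T_{a,s}(u)>0,\qquad \big|\log (T_{a,s}(u)/S_{a,s})\big|\le\beta|J|\,\theta_{a+s}(u)\qquad(u\in\mathbb R).\tag2$$

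Also $\theta_2(0)E_{1,1}=\sigma-\sinh\eta$, so this particular impurity is one more site of the chain. Thus $Z_{L+1}/Z_L\to T_{1,1}(0)$, and
$$f=-\beta^{-1}\log T_{1,1}(0).\tag3$$

Write $N_{a,s}=T_{a,s+1}T_{a,s-1}+T_{a+1,s}T_{a-1,s}$.

**Proposition 2.** *For interior $(a,s)$ and real $u$,*
$$T_{a,s}(u+\tfrac i2)\,T_{a,s}(u-\tfrac i2)=N_{a,s}(u).\tag4$$

This is also proved in the appendix. We can now establish the property which is assumed in [10].

**Proposition 3.** *For interior $(a,s)$ and every $\beta\ge0$, the function $T_{a,s}$ has no zeros in the strip $|\mathrm{Im}\,u|\le\frac12$. On the real line,*
$$\log T_{a,s}=K*\log\big(T_{a,s+1}T_{a,s-1}+T_{a+1,s}T_{a-1,s}\big).\tag5$$

*Proof.* By (1) and (2), both terms of $N_{a,s}$ are non-negative on $\mathbb R$ and at least one is positive. By (4), $T_{a,s}$ has no zero on the lines $\mathrm{Im}\,u=\pm\frac12$, whatever the value of $\beta\geq0$.

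The strip modulo $\pi/\eta$ is a compact cylinder. By the argument principle, the number of zeros in it is a continuous function of $\beta$, the fugacities being held fixed. This number is zero at $\beta=0$, and therefore for all $\beta$.

So $T_{a,s}$ has a logarithm $\phi$ which is holomorphic near the strip and real on $\mathbb R$. It is periodic and satisfies $\phi(\bar u)=\overline{\phi(u)}$. For real $u$ the sum $\phi(u+\frac i2)+\phi(u-\frac i2)$ is real, so by (4) it equals $\log N_{a,s}(u)$. Passing from $\phi$ to this sum multiplies the Fourier coefficient of $e^{i\nu u}$ by $2\cosh\frac\nu2$. This gives (5). ∎

Now allow $q\ge1$. Consider positive continuous functions $T_{a,s}$ on $\mathbb R$, indexed by $\mathbb H$ and extended by zero outside it. Call such a family *admissible* if the norms $\|\log(T_{a,s}/S_{a,s})\|_\infty$ are finite and are $o(a+s)$.

**Proposition 4.** *Equations (1) and (5) have at most one admissible solution.*

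*Proof.* For two solutions put $\delta_{a,s}=\sup_u\log(T_{a,s}/\tilde T_{a,s})$. This is $o(a+s)$, and it vanishes if $a=0$ or $s=0$. Since $\int K=\frac12$, equation (5) shows that at an interior point $\delta$ is at most its average over one of the pairs of opposite neighbours lying in $\mathbb H$.

Let $\psi=a+s+\sqrt a+\sqrt s$ and $\epsilon>0$. The function $\delta-\epsilon\psi$ tends to $-\infty$, so it attains its maximum on $\mathbb H$. As $\psi$ is strictly concave in each variable, the maximum is not attained at an interior point. Hence $\delta\le\epsilon\psi$ for every $\epsilon$, and $\delta\le0$. Exchanging the two solutions completes the proof. ∎

We arrive at our main result.

**Theorem 2.** *Let $q\ge1$, $J\in\mathbb R$ and $\beta>0$, and let the fugacities be arbitrary positive numbers. The integral equations (5), imposed at the interior points of $\mathbb H$ with boundary values (1), have exactly one admissible solution. It satisfies (2), and the free energy of the $U_q(gl(m|n))$ chain is*
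$$f=-\beta^{-1}\log T_{1,1}(0).$$

*Proof.* For $q>1$ this follows from (2), (3) and propositions 3 and 4.

Now let $\eta\to0$. By (2), each $\log T_{a,s}$ stays uniformly bounded. By (5) and $K'\in L^1$, it stays equicontinuous. Along a subsequence all these functions converge locally uniformly. By dominated convergence the limit satisfies (1), (2) and (5) with $\eta=0$, and it is unique by proposition 4. Formula (3) passes to the limit because $f$ is continuous in the two-site interaction. ∎

To obtain the customary form of the TBA equations, set
$$Y_{a,s}=\frac{T_{a,s+1}T_{a,s-1}}{T_{a+1,s}T_{a-1,s}}\in[0,\infty]$$
at interior points, and $Y_{a,0}=Y_{0,s}^{-1}=0$. Let $\kappa=\theta_1-K*\theta_2$, which is $\pi K$ when $q=1$.

Suppose $(a,s)$ is interior, with $a<m$ or $s<n$. Apply (5) to each interior factor of $Y_{a,s}$. For the other factors use $\theta_k=K*(\theta_{k+1}+\theta_{k-1})$ when $k\ge2$, and $\theta_1=K*\theta_2+\kappa$. The terms $T_{a\pm1,s\pm1}$ cancel, leaving
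$$\log Y_{a,s}=-2\beta J\kappa\,\delta_{a1}\delta_{s1}+K*\log\frac{(1+Y_{a,s+1})(1+Y_{a,s-1})}{(1+Y_{a+1,s}^{-1})(1+Y_{a-1,s}^{-1})}.\tag6$$

On the outer edges of $\mathbb H$, equation (5) is linear in $\log T$. Put $\mathbf x=\prod x_i$ and $\mathbf y=\prod y_j$. Then $S_{m,n+k}=\mathbf x^kS_{m,n}$ and $S_{m+k,n}=\mathbf y^kS_{m,n}$ [18]. For $m\geq1$ and $n\geq1$ respectively, it follows that
$$\log T_{m,n+k}=k\log\mathbf x+p_k*\log T_{m,n},\qquad \log T_{m+k,n}=k\log\mathbf y+p_k*\log T_{m,n}.\tag7$$
Indeed, both sides obey the same recursion in $k$. The supremum norm of their difference is thus a bounded convex sequence which vanishes at $k=0$, and so is zero.

When $m,n\ge1$, equations (5) and (7) give at the corner
$$Y_{m,n}=\frac{\mathbf x\,T_{m,n-1}}{\mathbf y\,T_{m-1,n}},\qquad 
\log T_{m,n}=p_1*\log\big[\mathbf y\,T_{m-1,n}(1+Y_{m,n})\big].\tag8$$
For the second formula, observe that both sides solve $\phi=K*p_1*\phi+K*\log[\mathbf y\,T_{m-1,n}(1+Y_{m,n})]$, which is a contraction.

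## 4. Examples

We begin with $U_q(gl(2))$. Up to a boundary term,
$$H_L=2J\sum_j\Big(\mathsf s^x_j\mathsf s^x_{j+1}+\mathsf s^y_j\mathsf s^y_{j+1}+\cosh\eta\,\big(\mathsf s^z_j\mathsf s^z_{j+1}+\tfrac14\big)\Big).$$
Both signs of $J$ are allowed, so this covers the Heisenberg chain and every XXZ chain with $|\Delta|\ge1$, in any longitudinal field. With $Y_s=Y_{1,s}$ and $Y_0=0$, equations (6) and (2) give
$$\log Y_s=-2\beta J\kappa\,\delta_{s1}+K*\log\big[(1+Y_{s-1})(1+Y_{s+1})\big],\qquad 
\lim_{s\to\infty}\frac{\log Y_s}{s}=\Big|\log\frac{x_1}{x_2}\Big|,$$
the limit being uniform in $u$. By (7), $T_{2,1}=x_1x_2e^{-\beta J\theta_3}$, whence
$$f=-J\int K\,(\theta_1-\theta_3)\,du-\frac{\log (x_1x_2)}{2\beta}-\frac1\beta\int K\log(1+Y_1)\,du .$$
These are the equations of Gaudin and Takahashi [7]. They have only one solution with each $\log Y_s$ bounded. For if there were two, the sequence $\|\log(Y_s/\tilde Y_s)\|_\infty$ would be convex, zero at $s=0$ and $o(s)$.

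Next take $(m,n)=(1,2)$. For $q=1$ and $J=-1$ this is the supersymmetric $t$-$J$ model, up to a shift of the chemical potential. The even basis vector is the hole. Writing $\xi_a=Y_{a,1}^{-1}$ and $Y=Y_{1,2}$, equations (5), (6) and (8) become
$$\begin{aligned}
\log\xi_1&=2\beta J\kappa+K*\log\frac{1+\xi_2}{1+Y},\\
\log\xi_a&=K*\log\big[(1+\xi_{a-1})(1+\xi_{a+1})\big]\qquad(a\ge2),\\
\log Y&=\log\frac{x_1}{y_1y_2}-\beta J\theta_2+\log T_{1,1},\\
\log T_{1,1}&=\tfrac12\log(y_1y_2)+\beta J\,K*(\theta_3-\theta_1)+K*p_1*\log(1+Y)+K*\log(1+\xi_1),
\end{aligned}$$
with $a^{-1}\log\xi_a\to|\log(y_1/y_2)|$. This is a system of the type proposed in [2, 10]. The case $q>1$ gives the quantum analogue of the $t$-$J$ model, and $(m,n)=(2,2)$ gives the model of [4].

The case $gl(1|1)$ with $q=1$ provides a check. Substituting $2u=\tan(k/2)$ in (8) gives
$$-\beta f=\log y_1+\beta J+\int_{-\pi}^{\pi}\log\Big(1+\frac{x_1}{y_1}e^{-2\beta J(1+\cos k)}\Big)\frac{dk}{2\pi},$$
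which is the free fermion result.

Finally we let $\beta\to\infty$ with the chemical potentials $\beta^{-1}\log x_i$ and $\beta^{-1}\log y_j$ fixed. The compactness argument of theorem 2 shows that $\beta^{-1}\log T_{a,s}$ converges to a solution of
$$t_{a,s}=K*\max\{t_{a,s+1}+t_{a,s-1},\ t_{a+1,s}+t_{a-1,s}\},\qquad t_{0,s}=J\theta_s,\quad t_{a,0}=-J\theta_a.\tag9$$
The maximum is over the pairs lying in $\mathbb H$, and $t_{a,s}-\lim\beta^{-1}\log S_{a,s}$ is uniformly bounded. The proof of proposition 4 shows that such a solution is unique. The ground state energy per site, chemical potentials included, is therefore $-t_{1,1}(0)$.

For instance, take $gl(m)$ with $m\geq2$, $q=1$, $J>0$ and zero chemical potentials. Let $r_a$ have Fourier transform $\sinh\frac{(m-a)\nu}2/\sinh\frac{m\nu}2$. It is a non-negative function for $1\le a\le m$. Put
$$t_{a,s}=J(2\pi\,p_s*r_a-\theta_{a+s})\qquad(s\ge1).$$
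For $0<a<m$, convolving the second sum in (9) with $K$ gives $t_{a,s}$. The first sum equals the second if $s\ge2$, and is smaller by $2\pi Jr_a$ if $s=1$. For $a=m$ only the first sum occurs, and (9) holds as well. The ground state energy per site is thus
$$J\Big(1-2\int_0^1\frac{1-z^{m-1}}{1-z^m}\,dz\Big),$$
which proves Sutherland's formula [1].

## 5. Conclusion

We have shown that the TBA equations give the free energy of every $U_q(gl(m|n))$ chain in the vector representation, for $q\ge1$ and at all temperatures. The zero-free property on which earlier derivations relied is a consequence of the self-adjointness of an impurity Hamiltonian. The proof makes no use of Bethe roots, and it asserts nothing about their arrangement in individual eigenstates.

We have not treated $|q|=1$ with $q\neq1$, which includes the XXZ chain with $|\Delta|<1$. Nor have we treated $U_q(osp(2|2n))$, or chains such as [21] whose sites carry a one-parameter typical module. Extending the argument to these cases requires a closed set of fusion relations among self-adjoint impurities.

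## Appendix

We first prove proposition 1, using Araki's method for imaginary time evolution [19].

Let $h$ be the norm of one term of $H_L$. Expand $B(t)=e^{tH_L}Be^{-tH_L}$ in nested commutators. A commutator with the bonds $j_1,\dots,j_k$, in this order, vanishes unless $j_1=1$ and $j_{i+1}\le1+\max(j_1,\dots,j_i)$ for all $i$. The number of such sequences is the Bell number $b_k$, and $\sum b_kz^k/k!=e^{e^z-1}$ is entire. Put $B_\ell(t)=e^{tH_\ell}Be^{-tH_\ell}$. The two expansions agree in orders $k<\ell$, so for $L\ge\ell$
$$\|B(t)-B_\ell(t)\|\le2\|B\|\sum_{k\ge\ell}b_k\frac{(2h|t|)^k}{k!}.$$
The same holds for $B'$, with the last $\ell$ sites in place of the first.

The operator $\Gamma(t)=e^{tH_L}e^{-t(B+H_L+B')}$ solves $\dot\Gamma=-(B(t)+B'(t))\Gamma$. Let $\Gamma_\ell$ and $\Gamma'_\ell$ solve the equations with $B_\ell(t)$ alone and $B'_\ell(t)$ alone. For $L\ge2\ell$ they act on disjoint factors. By Gronwall's inequality, $\|\Gamma(\beta)-\Gamma_\ell(\beta)\Gamma'_\ell(\beta)\|\to0$ as $\ell\to\infty$. This is uniform in $L\geq 2\ell$ and locally uniform in $\beta,B,B'$.

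Let $\rho_L$ be the state with density matrix $De^{-\beta H_L}/Z_L$. Put $O_\ell=\mathrm{Tr}_W\,D\,\Gamma_\ell(\beta)$, where $D$ acts on $W$ only, and define $O_\ell'$ similarly. Then
$$Z_L(B|B')/Z_L=\rho_L(O_\ell O'_\ell)+o(1)\qquad(\ell\to\infty),\tag{10}$$
with the same uniformity.

Place the left half of the chain at the start of one half-line. Place the right half, read from its end, at the start of another. Extend $\rho_L$ by the normalized trace on the unused spins. It is then a KMS state for the dynamics generated by $\beta H_L-\log D$. The bond joining the two halves recedes to infinity, so these dynamics converge strongly to that of two uncoupled half-chains.

By theorem 1, $\rho_L$ converges to the unique KMS state of the pair. This is the product $\varphi\otimes\varphi'$ of the KMS states of the half-chains. The same holds if $\beta$ is replaced by any sequence $\beta_L\to\beta$, so the convergence is locally uniform in $\beta$. Letting $L\to\infty$ and then $\ell\to\infty$ in (10) proves proposition 1, with $\tau(B)=\lim\varphi(O_\ell)$ and $\tau'(B')=\lim\varphi'(O'_\ell)$. ∎

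We turn to proposition 2, so that $q>1$. The affine Hecke algebra $\widehat{\mathcal H}_d$ is generated by $\mathcal H_d$ and commuting invertible elements $X_1,\dots,X_d$. The relations are $X_{i+1}=\sigma_iX_i\sigma_i$, and $\sigma_iX_k=X_k\sigma_i$ for $k\ne i,i+1$.

We consider finite-dimensional modules on which no $X_k$ has $1$ or $q^{\pm2}$ as an eigenvalue. This class is closed under subquotients and under the induction product $M\circ N$. Its unit is the module $\mathbb C$ with $d=0$.

Let $F(M)$ be the quotient of $V^{\otimes d}\otimes M$ by the images of the operators $\sigma_i\otimes1-1\otimes\sigma_i$. This is the Schur-Weyl functor of [22]. It is exact because $\mathcal H_d$ is semisimple.

For commuting arguments put $R_i(x,y)=\sigma_i+\omega x/(y-x)$, with $\sigma_i$ acting on copies of $V$. The Hecke relations give
$$R_i(y,z)R_{i+1}(x,z)R_i(x,y)=R_{i+1}(x,y)R_i(x,z)R_{i+1}(y,z).\tag{11}$$
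On $V^{\otimes(d+1)}\otimes M$ define
$$\Lambda_M(\xi)=R_1(X_1,\xi)\cdots R_d(X_d,\xi).$$

**Lemma A1.** *For $\xi$ near $1$, $\Lambda_M(\xi)$ induces an invertible map $F(M)\otimes V\to V\otimes F(M)$, which commutes with $D$ and is natural in $M$. Moreover $F(M\circ N)=F(M)\otimes F(N)$ and $\Lambda_{M\circ N}=(\Lambda_M\otimes1)(1\otimes\Lambda_N)$.*

*Proof.* Let $\tilde\Lambda$ be $\Lambda=\Lambda_M(\xi)$ with $X_i$ and $X_{i+1}$ exchanged. By (11),
$$\Lambda\,R_i(X_{i+1},X_i)=R_{i+1}(X_{i+1},X_i)\,\tilde\Lambda .$$
In the localization of $\widehat{\mathcal H}_d$ at its centre, the element $\phi_i=\sigma_i+\omega X_{i+1}/(X_i-X_{i+1})$ exchanges $X_i$ and $X_{i+1}$. Hence $\Lambda(1\otimes\phi_i)=(1\otimes\phi_i)\tilde\Lambda$. Subtracting, we obtain
$$\Lambda\,(\sigma_i\otimes1-1\otimes\sigma_i)=(\sigma_{i+1}\otimes1-1\otimes\sigma_i)\,\tilde\Lambda .$$
The denominators $X_i-X_{i+1}$ have cancelled, so this holds on $M$, and $\Lambda$ descends.

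Each $R_k(X_k,1)$ is invertible by our assumption on the eigenvalues. For the last assertion, $M\circ N=\mathcal H_{d+e}\otimes_{\mathcal H_d\otimes\mathcal H_e}(M\otimes N)$, and the $X_k$ preserve the subspace $M\otimes N$. ∎

With a dot for $\partial_\xi$, and everything evaluated at $\xi=1$, set
$$B_M=\omega\Lambda_M^{-1}\dot\Lambda_M,\qquad B'_M=\omega\dot\Lambda_M\Lambda_M^{-1},\qquad \chi(M)=\tau(JB_M).$$

**Lemma A2.** *The function $\chi$ is additive on short exact sequences, and $\chi(M\circ N)=\chi(M)\chi(N)$.*

*Proof.* A submodule of $M$ gives a subspace of $F(M)\otimes V^{\otimes L}$ preserved by $D$, $H_L$ and $B_M$. So $Z_L(JB_M|\cdot)$ is additive, and hence so is $\chi$.

Let $\Lambda_j$ be the copy of $\Lambda_N$ which moves $F(N)$ past site $j$. Repeated use of (11) gives
$$R(\xi,\xi')\Lambda_{j+1}(\xi')\Lambda_j(\xi)=\Lambda_{j+1}(\xi)\Lambda_j(\xi')R(\xi,\xi'),$$
where $R$ acts on the sites $j,j+1$. Put $\xi=1$ and $\xi'=1+\epsilon$, so that $R=\omega/\epsilon+\sigma_j$. The constant term in $\epsilon$ is Sutherland's relation [23],
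$$\Lambda_{j+1}\Lambda_j\sigma_j-\sigma_j\Lambda_{j+1}\Lambda_j=\omega(\dot\Lambda_{j+1}\Lambda_j-\Lambda_{j+1}\dot\Lambda_j).$$
Let $\mathcal T=\Lambda_L\cdots\Lambda_1$. The sum over $j$ telescopes to
$$\mathcal T\,(JB_N+H_L)=(H_L+JB'_N)\,\mathcal T .$$

By lemma A1, $B_{M\circ N}=B_N+\Lambda_1^{-1}B_M\Lambda_1$. The operators $\Lambda_2,\dots,\Lambda_L$ act neither on $F(M)$ nor on site 1. Conjugation by $\mathcal T$ therefore carries $JB_{M\circ N}+H_L$ to $JB_M+H_L+JB'_N$. Since $\mathcal T$ commutes with $D$,
$$Z_L(JB_{M\circ N}|\cdot)=Z_L(JB_M|JB'_N).$$
Proposition 1 now gives $\chi(M\circ N)=\chi(M)\,\tau'(JB_N')$. Taking $M=\mathbb C$ shows that $\tau'(JB'_N)=\chi(N)$. ∎

Let $w\in\mathbb C$ be such that $q^{2w}$ is not real, and put $\zeta=q^{2w+s-a}$. Let $M_{a,s}(w)$ be the rectangular module $U_{(s^a)}$, with $d=as$, extended to $\widehat{\mathcal H}_d$ by
$$X_d=\zeta,\qquad X_k=\sigma_k^{-1}X_{k+1}\sigma_k^{-1}.$$
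Then $F(M_{a,s}(w))=W_{a,s}$. By Young's seminormal form, the joint eigenvalues of $(X_d,\dots,X_1)$ are $(\zeta q^{-2c_1},\dots,\zeta q^{-2c_d})$. Here $(c_1,\dots,c_d)$ runs over the content sequences of the standard tableaux of the rectangle.

**Lemma A3.** *For $(a,s)\neq(0,0)$ and real $u$, with $w=iu$ as above or shifted by $\pm\frac12$ when $(a,s)$ is interior,*
$$\chi(M_{a,s}(w))=e^{-\beta Jc_{a,s}(w)}\,T_{a,s}(-iw),$$
*where*
$$c_{a,s}(w)=\sinh\eta\,\Big[\tfrac12\coth\eta\big(\tfrac{a+s}2-w\big)-\tfrac12\coth\eta\big(\tfrac{a+s}2+w\big)+\coth\eta\big(w+\tfrac{s-a}2\big)\Big].$$

*Proof.* Outside $\mathbb H$ both sides vanish. If $as=0$ then $\chi=1$, and the claim follows from (1) because $c_{0,s}=\theta_s$ and $c_{a,0}=-\theta_a$. Let $d\ge1$.

Put $\alpha=\sigma_1\cdots\sigma_d$ and $\bar\alpha=\sigma_1^{-1}\cdots\sigma_d^{-1}$. Let $\pi$ be the quotient map onto $V\otimes F(M)$. We claim that, for any $\mathcal H_d$-module $M$ extended as above,
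$$\pi\Lambda_M(\xi)=\pi\,\frac{\xi\alpha-\zeta\bar\alpha}{\xi-\zeta}.\tag{12}$$
This is clear for $d=1$. For $d>1$, let $\alpha'$ and $\bar\alpha'$ be the same products without their first factors. The operators $\sigma_{i+1}\otimes1-1\otimes\sigma_i$ with $i\ge2$ commute with $R_1(X_1,\xi)$. By induction we may therefore replace $R_2\cdots R_d$ by $(\xi\alpha'-\zeta\bar\alpha')/(\xi-\zeta)$.

Now $R_1(X_1,\xi)=(\xi\sigma_1-X_1\sigma_1^{-1})/(\xi-X_1)$, and
$$(\xi\sigma_1-X_1\sigma_1^{-1})(\xi\alpha'-\zeta\bar\alpha')-(\xi-X_1)(\xi\alpha-\zeta\bar\alpha)=\xi\omega\,(X_1\alpha'-\zeta\bar\alpha').$$
On $M$ we have $X_1=\zeta\sigma_1^{-1}\cdots\sigma_{d-1}^{-1}\sigma_{d-1}^{-1}\cdots\sigma_1^{-1}$, so $\pi X_1=\zeta\pi\bar\alpha'\alpha'^{-1}$. Thus $\pi$ annihilates the right side, and (12) follows.

Since $\alpha^{-1}\bar\alpha=\Omega^{-1}$, equation (12) gives
$$B_M=\frac{\omega}{1-\zeta\Omega^{-1}}-\frac{\omega}{1-\zeta}.$$
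On the eigenspace $E_{a,s}=\pm1$ we have $\zeta\Omega^{-1}=q^{2w\mp(a+s)}$. We also have $2/(1-e^{-2t})=1+\coth t$, and
$$\theta_k(-iw)=\tfrac12\sinh\eta\,\big[\coth\eta(\tfrac k2-w)+\coth\eta(\tfrac k2+w)\big].$$
Together these give $B_M=\theta_{a+s}(-iw)E_{a,s}+c_{a,s}(w)$, as required. ∎

The last lemma is a known form of the $T$-system [15, 24], of which we include a short proof.

**Lemma A4.** *For $a,s\ge1$, in the Grothendieck group,*
$$[M_{a,s}(w+\tfrac12)\circ M_{a,s}(w-\tfrac12)]=[M_{a,s+1}(w)\circ M_{a,s-1}(w)]+[M_{a+1,s}(w)\circ M_{a-1,s}(w)].$$

*Proof.* The formal character of a module is the sum of the words formed by the joint generalized eigenvalues of $(X_d,\dots,X_1)$. It is injective on the Grothendieck group, and it takes $\circ$ to the shuffle product, which is commutative [25]. Write the letter $q^{-2t}$ as $t$.

Start $a$ walkers at the points $z_i=-w+\frac12(a+1-s)-i$, $1\le i\le a$. Let each advance by $s$ unit steps, one step being taken at a time, and record the midpoints of the steps. Histories in which no two walkers meet correspond to standard tableaux. The recorded words are exactly those in the character of $M_{a,s}(w)$.

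Let $h(z,z')$ be the word of a single walker going from $z$ to $z'$. It is the empty word if $z'=z$, and zero if $z'-z<0$. In the shuffle algebra, $\det\big(h(z_j,z_i+s)\big)$ is a signed sum over all histories. Exchanging the futures of two walkers at the first collision preserves the word and reverses the sign. So this determinant is the character of $M_{a,s}(w)$.

Take the matrix of order $a+1$ belonging to $M_{a+1,s}(w)$. Its four corner minors of order $a$ belong to $M_{a,s}(w\pm\frac12)$ and $M_{a,s\pm1}(w)$. Its central minor belongs to $M_{a-1,s}(w)$. The Desnanot-Jacobi identity gives the result. ∎

To finish the proof of proposition 2, apply $\chi$ to lemma A4 with $w=iu$, using lemmas A2 and A3. Each term of $c_{a,s}(w)$ is a function of $w\pm\frac{a+s}2$ or of $w+\frac{s-a}2$. Hence
$$c_{a,s}(w+\tfrac12)+c_{a,s}(w-\tfrac12)=c_{a,s+1}(w)+c_{a,s-1}(w)=c_{a+1,s}(w)+c_{a-1,s}(w),$$
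and the exponential factors cancel. This proves (4) whenever $q^{2iu}$ is not real, and the remaining real $u$ follow by continuity. ∎
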